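\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\bA{\mathbb{A}}
\def\bH{\mathbb{H}}
\def\rH{\mathrm{H}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cY{\mathcal{Y}}
\def\sC{\mathsf{C}}
\def\sD{\mathsf{D}}
\def\sS{\mathsf{S}}
\def\g{\mathfrak{g}}
\def\fb{\mathfrak{b}}
\def\fh{\mathfrak{h}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\bi{\mathbf{i}}
\def\bj{\mathbf{j}}
\def\hG{{\widehat{G}}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
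\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Stratifications of abelian Hall categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the preprojective categorical Hall algebra of any quiver is the derived category of a properly stratified, monoidal abelian category. Its finite length objects are the Koszul-perverse sheaves of Cautis, and its strata are hearts of quasi-BPS categories. In particular every quasi-BPS category is the derived category of a noetherian algebra. In slope zero the quiver Hecke algebra is a corner of this algebra. We deduce a Langlands classification of the simple objects, and PBW bases which are unitriangular to the basis of simples. The main results hold for any representation of a reductive group.
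\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Q=(I,E)$ be a finite quiver. For $a \in \N^I$ let $\cY_a$ be the derived stack of representations of dimension $a$ equipped with an endomorphism $\phi$, divided by a two-dimensional torus as in Section \ref{sec:spaces}. With the Hall product, $\bigoplus_a \Coh(\cY_a)$ is a model for the categorical Hall algebra of the preprojective algebra of $Q$ \cite[Sect. 1.1]{Cau}.

Cautis \cite{Cau} constructed the Koszul-perverse t-structure on the subcategory of sheaves supported where $\phi$ is nilpotent. Its heart $\bH_Q$ is monoidal and of finite length, so its simples give a positive basis of the K-theoretic Hall algebra. On the other hand, P\u{a}durariu \cite{Pad} decomposed the categorical Hall algebra semi-orthogonally into products of quasi-BPS categories. There is one such category for each dimension vector and each slope $\mu \in \R$, and the slope depends on a parameter $\theta \in \R^I$ (Section \ref{sec:slopes}). We call its objects \emph{semistable} of slope $\mu$.

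In \cite[Sect. 1.3]{Cau} it is predicted that these two structures fit together, so that the abelian Hall category is properly stratified. Our main result establishes this for every quiver.

\begin{Theorem}\label{thm:main1}
The Koszul-perverse t-structure extends to a bounded t-structure on $\Coh(\cY_a)$ for which the Hall product is t-exact. Its heart $\cA$ is noetherian, and the objects of finite length in $\cA$ are those of $\bH_Q$. For every $\theta$ the following hold.
\begin{enumerate}
\item The t-structure restricts to every quasi-BPS category. The heart of a quasi-BPS category is the category of finitely generated bigraded modules over an algebra which is finite over a central polynomial subring or a quotient of one.
\item The category $\Coh(\cY_a)$, each quasi-BPS category, and their nilpotent parts are the bounded derived categories of their hearts.
\item $\cA$ is a union of Serre subcategories $\cA_1 \subset \cA_2 \subset \cdots$ with enough projectives. Each $\cA_r/\cA_{r-1}$ is the heart of the quasi-BPS category of a product of stacks $\cY_{a_1}, \dots, \cY_{a_k}$ with slopes $\mu_1 > \dots > \mu_k$. The quotient functor has exact adjoints $\Delta_r$ and $\nabla_r$, given by the Hall product in this order and in the opposite order.
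\item Every projective of $\cA_r$ has a filtration whose subquotients are $\Delta_j(\cP_j)$ with $j \le r$ and $\cP_j$ projective.
\end{enumerate}
\end{Theorem}

Parts (3) and (4) are what we mean by properly stratified. A stratum may have several simples, as for the fully stratified categories of \cite{BS}, and it need not be artinian. The prediction in \cite{Cau} is worded for a smaller category $\rH_Q$, defined by imposing nilpotency scheme-theoretically, which has the same simples as $\bH_Q$. The enlargement is necessary: part (4) fails for $\rH_Q$ in type $A_2$ (Section \ref{sec:A2}).

\subsection{Simple objects and PBW bases}

In \cite{Cau} the simples are indexed by vector bundles on nilpotent orbits. The stratification gives a second classification, adapted to the product. Write $|a| = \sum_i a_i$.

\begin{Theorem}\label{thm:main2}
Let $S_1, \dots, S_k \in \bH_Q$ be semistable simples with nonzero dimension vectors $a_1, \dots, a_k$ and slopes $\mu_1 > \dots > \mu_k$. Then $S_1 * \dots * S_k$ has a simple head, which occurs once as a composition factor. Every simple is obtained in this way from a sequence which is unique up to shifts. For the other composition factors of $S_1 * \dots * S_k$ the number $\sum_j |a_j| \mu_j^2$ is strictly smaller.
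\end{Theorem}

Let $q$ and $\kappa$ denote the classes of the loop shift and the Koszul shift.

\begin{Corollary}\label{cor:main}
The semistable simples of slope $\mu$ span a subalgebra $K^\mu \subset K_0(\bH_Q)$, and multiplication in order of decreasing slope is an isomorphism
$$\textstyle\bigotimes_\mu K^\mu \xrightarrow{\sim} K_0(\bH_Q)$$
over $\Z[q^{\pm 1},\kappa^{\pm 1}]$. The resulting PBW basis is unitriangular to the basis of simples, with coefficients in $\N[q^{\pm 1},\kappa^{\pm 1}]$.
\end{Corollary}

Slope subalgebras were introduced by Negu\c{t} \cite{Neg}, and an integral slope factorization is obtained in \cite{Kun}. What is new here is that one basis is compatible with all these factorizations at once. For affine $Q$ it is the basis of the positive half of the quantum toroidal algebra from \cite[Sect. 1.3]{Cau}.

\subsection{Quiver Hecke algebras}

The algebras in Theorem \ref{thm:main1} extend quiver Hecke (KLR) algebras to quantum loop groups, in the following sense.

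\begin{Theorem}\label{thm:main3}
Suppose $Q$ has no loops and $\theta=0$. The quiver Hecke algebra $R_a$ is the endomorphism algebra of a projective object in the heart of the quasi-BPS category of slope zero. Hence the finitely generated bigraded $R_a$-modules form a Serre quotient of this heart. Up to shifts, the simples which survive in the quotient correspond bijectively to Lusztig's dual canonical basis in weight $a$.
\end{Theorem}

We do not study the bar involution on $K_0(\bH_Q)$ in this paper.

\subsection{Other groups}

We prove Theorems \ref{thm:main1} and \ref{thm:main2} for an arbitrary connected reductive group $G$ and representation $N$ (Theorems \ref{thm:strat}, \ref{thm:real}, \ref{thm:proj} and Corollary \ref{cor:langlands}). This includes framed quivers and the commuting stack of any $G$. For $N=0$ the classification is Bezrukavnikov's construction of the Lusztig--Vogan bijection \cite{Bez}, and the derived equivalence for the nilpotent cone itself is due to Achar \cite{Ach}.

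\subsection{Methods and earlier work}

The semi-orthogonal decompositions which appear here are known at the triangulated level \cite{SvdB,Pad,PT,BPT}. The difficulty is to relate them to the t-structure, since semistability bounds the weights of a derived fiber and the derived fiber is far from t-exact. We replace it by local cohomology along a Borel subalgebra. This functor is t-exact and has the same extremal weights as the fiber. That local cohomology along half-dimensional subvarieties detects perverse coherent sheaves is an idea of Koppensteiner \cite{Kop}. Our use of it is modeled on the weight functors of Mirkovi\'c and Vilonen \cite{MV}.

The derived equivalence is first proved for $N=0$ and then transferred to all of $\Coh(\cY_a)$. It does not pass formally to quasi-BPS categories. For this we translate the factors of a Hall product away from each other, as in the construction of $\mathbf{r}$-matrices in \cite{KKK,Cau}. The translation plays the role that nearby cycles play in Beilinson's theorem on perverse sheaves \cite{Bei}.

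Theorem \ref{thm:main2} is an analogue of the cuspidal decomposition for quiver Hecke algebras \cite{TW}, and Theorem \ref{thm:main1} is an analogue of the homological results of \cite{BKM} in finite type. Koszul-perverse sheaves have been related to affine quiver Hecke algebras in type $A_1$ \cite{SVV} and, for Coulomb branches, in finite type \cite{CV}. Those comparisons use the Kac--Moody presentation of the loop algebra, which is not available for other quivers. A study of the Jordan quiver by Cautis, P\u{a}durariu and Toda is announced in \cite[Sect. 1.4]{Cau}.

\section{Weight functors}

We work over $\C$. Categories of sheaves are stable $\infty$-categories, $\Coh$ means bounded with coherent cohomology, and all functors are derived.

\subsection{The spaces}\label{sec:spaces}

Let $G$ be a connected reductive group with maximal torus $H$ and Weyl group $W$, and let $N$ be a finite dimensional representation. The torus $T = \C^\times \times \C^\times$ acts on $\g \times N$ by $(t_1^2\phi, t_1^{-1}t_2 x)$. We put $\hG = G \times T$, and likewise for subgroups. As in \cite{Cau} the two factors of $T$ are called loop and scaling, and $\{1\}$, $\la 1 \ra$ denote the twists by their characters.

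Put $N' = N\{2\}$ and let $i: Y \to \g \times N$ be the derived zero locus of
$$s: \g \times N \to N', \qquad s(\phi,x) = \phi \cdot x.$$
We write $\cY = [Y/\hG]$ and $\sC = \sC(G,N) = \Coh(\cY)$. The stack $\cY_a$ is the case $G = \prod_i GL(V_i)$ and $N = \bigoplus_{e} \Hom(V_{t(e)},V_{h(e)})$ with $\dim V_i = a_i$.

A homogeneous element of $Z = Z_G = \C[\g]^G$ maps each object of $\sC$ to a loop shift of itself. An object is \emph{nilpotent} if it is supported over the nilpotent cone. We write $\RHom_G$ for the complex of $T$-modules of $G$-equivariant maps.

\subsection{The t-structure}

For an irreducible, closed, $\hG$-stable subset $X \subset \g$ let $d(X)$ be the largest dimension of a $G$-orbit in $X$, and let $c(X)$ be the dimension of the image of $X$ in $\g/\!/G$. The fibers of $\g \to \g/\!/G$ contain finitely many orbits, so $\dim X = c(X)+d(X)$. Consider the perversity $p$ and its dual,
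$$p(X) = -\tfrac12 d(X), \qquad \bar p(X) = -\dim X - p(X) = -c(X) - \tfrac12 d(X).$$
Both increase weakly when $X$ shrinks. By \cite[Sect. 3]{AB} they therefore define t-structures on $\Coh^{\hG}(\g)$. Here $K \in {}^pD^{\le 0}$ if $j \le p(X)$ for all $X \subset \supp \cH^j(K)$, and Grothendieck duality $\D$ on $\g$ exchanges ${}^{\bar p}D^{\le 0}$ with ${}^pD^{\ge 0}$.

The \emph{Koszul degree} in a complex of $T$-modules is the cohomological degree minus the scaling weight. The scaling torus acts trivially on $\g$, so $K = \bigoplus_n K_n$ according to its weights. We use on $\Coh^\hG(\g)$ the t-structure whose heart consists of the $K$ with every $K_n[n]$ perverse for $p$. Tensoring with a finite dimensional complex of $\hG$-modules in Koszul degree zero is t-exact. A \emph{shift} will mean a composition of loop shifts and Koszul shifts $[1]\la -1 \ra$ or their inverses.

Let $\sigma: \g \to \g \times N$ be the zero section. The functor
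$$\Phi = \sigma^* i_* : \sC \to \Coh^\hG(\g)$$
is conservative by Nakayama's lemma for the scaling weight. Now $Y$ is the derived kernel of a map of bundles of scaling weight one on $\g$. In this situation there is a unique t-structure on $\sC$ for which $\Phi$ is t-exact (\cite[Thm. 3.1]{CW}, in the form \cite[Prop. 3.1]{Cau}). It is bounded, and we denote its heart by $\cA = \cA(G,N)$. On the nilpotent cone $p$ is the middle perversity, so on nilpotent objects we recover the Koszul-perverse t-structure of \cite[Sect. 3.5]{Cau}. Away from the nilpotent cone $p$ is not self-dual and the heart does not have finite length.

The left adjoint of $\Phi$ is
$$\Psi(K) = i^*\sigma_*(K \otimes \det N[-\dim N]).$$
Koszul resolutions give $\Phi\Psi(K)$ a filtration with subquotients
\begin{equation}\label{eq:PhiPsi}
K \otimes \Lambda^j N[-j] \otimes \Lambda^k N'^*[k].
\end{equation}
Thus $\Psi$ is also t-exact.

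\subsection{Local cohomology}

Let $\fb = \fh \oplus \fn$ be a Borel subalgebra and $\bar\fn$ the opposite nilradical. Define
$$\Gamma(F) = R\Gamma_{\fb}(\g, \Phi F).$$
This is a complex of $H \times T$-equivariant $\C[\g]$-modules, which we grade by Koszul degree. Note that $R\Gamma_\fb(\cO_\g) = M[-\dim \fn]$ where
\begin{equation}\label{eq:M}
M = \Sym(\fb^*) \otimes \Sym(\bar\fn) \otimes \det \bar\fn.
\end{equation}
The degree in $\Sym(\bar\fn)$ gives an increasing filtration of $M$ whose subquotients are free $\C[\fb]$-modules. Since $\C[\fh]$ is finite and free over $Z$, it follows that $M$ is flat over $Z$ and that each of its $H$-weight spaces is finitely generated. So each $H$-weight space $\Gamma_\chi(F)$ has finitely generated cohomology over $Z$.

\begin{Proposition}\label{prop:exact}
The functor $\Gamma$ is t-exact.
\end{Proposition}
\begin{proof}
We must show that $R\Gamma_\fb$ takes the $p$-perverse t-structure to the standard one. Let $V \subset \g$ be closed with ideal $I_V$. We first claim that
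\begin{equation}\label{eq:estimate}
\dim(V \cap \supp \cH^j K) \le -j \text{ for all } j \quad \Longrightarrow \quad R\Gamma_V(\D K) \in D^{\ge 0}.
\end{equation}
Indeed $R\Gamma_V(\D K)$ is the colimit of the $\D(K \otimes \cO/I_V^k)$. The $j$th cohomology sheaf of $K \otimes \cO/I_V^k$ has support of dimension at most $-j$, so its dual lies in $D^{\ge j}$. This gives the claim.

Every adjoint orbit meets $\fb$ in a subset of at most half its dimension \cite[Thm. 3.3.7]{CG}. Hence for $X$ as above
$$\dim(X \cap \fb) \le -\bar p(X), \qquad \dim(X \cap \bar\fn) \le -p(X).$$
By \eqref{eq:estimate} the first inequality shows that $R\Gamma_\fb$ takes ${}^pD^{\ge 0}$ to $D^{\ge 0}$. The second shows that $R\Gamma_{\bar\fn}(\D K) \in D^{\ge 0}$ for $K \in {}^pD^{\le 0}$.

Since $\fb \cap \bar\fn = 0$, the residue at the origin gives a pairing
$$R\Gamma_\fb(K) \otimes R\Gamma_{\bar\fn}(\D K) \to R\Gamma_{\{0\}}(\D \cO) \to \C.$$
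For $K = \cO$ it is perfect on $H \times T$-weight spaces, by \eqref{eq:M}. The same then holds for all $K$, using a finite free resolution. Thus $R\Gamma_\fb(K) \in D^{\le 0}$ for $K \in {}^pD^{\le 0}$.
\end{proof}

\subsection{Extremal weights}\label{sec:extremal}

For $F \in \sC$ let $F_0$ be the fiber of $\Phi F$ at $0 \in \g$. We denote by $\wt(F)$ the set of $H$-weights in its cohomology and by $[F]$ its character, a Laurent polynomial on $H \times T$. The loop weight makes $\C[\g]$ a connected graded ring. So $\Phi F$ has a minimal free resolution, with generators $H^*(F_0)$. In particular $\wt(F)$ is empty only if $F=0$.

Fix a $W$-invariant real weight $\theta$. For a real cocharacter $\xi$ of $H$ put
$$\nu_N(\xi) = \sum_{\beta} \min(0, \la \xi,\beta \ra), \qquad h_F(\xi) = \max_{\chi \in \wt(F)} \la \xi, \chi+\theta \ra + \nu_N(\xi),$$
where $\beta$ runs over the weights of $N$ with multiplicity. For $F \ne 0$ the function $h_F$ is continuous, $W$-invariant and positively homogeneous. We set $h_0 = -\infty$. For a Laurent polynomial $f$ let $\deg_\xi f$ be the largest value of $\xi$ on its monomials, and extend this additively to rational functions.

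The sign of $\xi$ splits any $H$-module as $V = V^- \oplus V^\xi \oplus V^+$. Let $P = LU$ be the parabolic subgroup with $\fl = \g^\xi$ and $\fp = \fl \oplus \g^+$, and put $u = \dim U$. We write $Y^\xi$, $\cY^\xi$ and $\sC^\xi$ for the objects attached to $(L,N^\xi)$, and we define $h_E$ for $E \in \sC^\xi$ using $N^\xi$ and the same $\theta$. Since $\xi$ is a real cocharacter of a central torus of $L$ which acts trivially on $Y^\xi$, there is a decomposition $\sC^\xi = \bigoplus_{c \in \R} \sC^\xi(c)$ according to the value $c$ of $\la \xi, \chi+\theta \ra$ on the weights $\chi$.

Let $Y'' \subset \g \times N$ be the derived zero locus of the component of $s$ in $N'^\xi$. It contains $Y$, and its restriction to $\fl \times N^\xi$ is $Y^\xi$. Pushing forward to $Y''$ and then pulling back gives a functor $\res: \sC \to \sC^\xi$ with $\Phi(\res F) = (\Phi F)|_\fl$. Put
$$\delta_\xi = \det(N^-)\{2u\}[-u-\dim N^-],$$
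and let $J_\xi^c F$ be the component of $\res F \otimes \delta_\xi$ in $\sC^\xi(c)$.

We will apply $J^c_\xi$ only to objects with $h_F(\xi) \le c$. For these, $J^c_\xi F \ne 0$ exactly when $h_F(\xi)=c$. In that case the definitions give, for any $\eta$ and all small $\epsilon>0$,
\begin{equation}\label{eq:derivative}
h_F(\xi+\epsilon\eta) = c + \epsilon\, h_{J^c_\xi F}(\eta).
\end{equation}

\begin{Proposition}\label{prop:extremal}
The functor $\Gamma$ is conservative. Moreover:
\begin{enumerate}
\item $h_F$ is the maximum of $h_{F'}$ over the cohomology objects $F' \in \cA$ of $F$, and $h_F = \max(h_{F'},h_{F''})$ for a short exact sequence $F' \to F \to F''$ in $\cA$,
\item $J^c_\xi$ is t-exact on the subcategory where $h_F(\xi) \le c$,
\item if $F \in \cA$ is nonzero then $[F] \ne 0$ and $\deg_\xi [F] = \max \la \xi, \wt(F) \ra$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Choose $\fb \subset \fp$, and let $\Gamma_L$ and $M_L$ be defined using $\fb \cap \fl$. By \eqref{eq:M} the part of $M$ on which $\xi$ is largest is $M_L \otimes \det \g^-$. Functions of positive $\xi$-weight kill this part. Functions of weight zero act on it through their restriction to $\fl$.

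Suppose $h_F(\xi) \le c$ and put $c' = c + \la \xi, \det \g^- - \det N^- - \theta \ra$. Tensoring the minimal resolution of $\Phi F$ with $M$ shows that all $\xi$-weights of $\Gamma(F)$ are at most $c'$, and that the part of weight $c'$ is
\begin{equation}\label{eq:top}
\Gamma_L(J^c_\xi F) \otimes \delta_\xi^{-1} \otimes \det \g^-[-u].
\end{equation}
The line $\delta_\xi^{-1} \otimes \det \g^-[-u]$ has Koszul degree zero.

If $\xi$ is regular then $L=H$ and $\Gamma_L$ is the functor of global sections of $\Phi$, which is conservative. Taking $c = h_F(\xi)$ we see that $\Gamma$ is conservative. This applies to every group, in particular to every $L$. So for all $\xi$ the largest $\xi$-weight in the cohomology of $\Gamma(F)$ equals $h_F(\xi)$ up to a constant independent of $F$. Now (1) follows from Proposition \ref{prop:exact}, and (2) follows from \eqref{eq:top}.

The character of $\Gamma(F)$ is $\pm[F]$ times that of $M$. If $F \in \cA$ then each $H \times T$-weight space of $\Gamma(F)$ lies in a single degree, so nothing cancels in this character. This gives (3).
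\end{proof}

Let $\Sigma$ be the set of weights in a bounded convex set. By (1) the objects of $\cA$ with $\wt(F) \subset \Sigma$ form a Serre subcategory. Put
$$\Gamma^\Sigma = \bigoplus_{\chi \in \Sigma} \Gamma_{\chi + \det \bar\fn}.$$

\begin{Corollary}\label{cor:faithful}
On this subcategory $\Gamma^\Sigma$ is an exact, faithful functor to finitely generated $Z$-modules. The category $\cA$ is noetherian, and an object of $\cA$ has finite length if and only if it is nilpotent.
\end{Corollary}
\begin{proof}
By \eqref{eq:top} with $\xi$ regular, $\Gamma^\Sigma$ kills no nonzero object. This gives faithfulness and hence noetherianity. If $F$ is nilpotent then $\Gamma^\Sigma(F)$ is finite dimensional, so $F$ has finite length. A homogeneous element of $Z$ of positive degree acts on a simple object either by zero or invertibly, and Nakayama's lemma for $\Gamma^\Sigma$ excludes the second case. So simples are nilpotent.
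\end{proof}

\section{The stratification}

\subsection{Induction}

Let $Y_P$ be the derived zero locus of
$$s: \fp \times (N^\xi \oplus N^+) \to N'^\xi \oplus N'^+$$
and put $\cY_P = [Y_P/\widehat{P}]$. In the correspondence $\cY^\xi \xleftarrow{\pi} \cY_P \xrightarrow{m} \cY$ the map $\pi$ has finite Tor-dimension and $m$ is proper. Define
$$\Ind_\xi = m_*\pi^*[u] : \sC^\xi \to \sC.$$
For quivers this is the iterated Hall product of \cite{Cau}, up to a loop shift.

For an $H \times T$-module $V$ write $\lambda(V) = \prod (1-e^{-\beta})$, the product over its weights. Put
$$\zeta_\xi = (-1)^u \frac{\lambda(\g^-)\,\lambda(N^-)\,\lambda(N'^+)}{\lambda(\g^-\{-2\})}.$$
The term of $\zeta_\xi$ of top $\xi$-degree is the inverse of the character of $\delta_\xi$.

\begin{Proposition}\label{prop:ind}
The functor $\Ind_\xi$ is t-exact. For $E \in \sC^\xi$ and any $\eta$ we have
\begin{gather}
\label{eq:shuffle} [\Ind_\xi E] = \sum_{w \in W/W_L} w([E]\,\zeta_\xi), \\
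\label{eq:hbound} h_{\Ind_\xi E}(\eta) \le \max_{w \in W} h_E(w\eta).
\end{gather}
\end{Proposition}
\begin{proof}
Suppose first that $N=0$. Then $m$ is the map $G \times^P \fp \to \g$, and \eqref{eq:shuffle} is the localization formula on $G/P$. The complex $\Gamma(\Ind_\xi E)$ is the cohomology of $\pi^*E[u]$ with support in $m^{-1}(\fb)$. Filter this support by the $B$-orbits in $G/P$. Let $\bar U$ be opposite to $U$, and put $B' = w^{-1}Bw$. The piece lying over the orbit of $w$ is closed in the chart $w\bar U \times \fp \cong (\bar U \times \g^+) \times \fl$, where it equals
$$\big( (\bar U \cap B') \times (\g^+ \cap \fb') \big) \times (\fl \cap \fb').$$
The first factor is a coordinate subspace of codimension $u$ in $\bar U \times \g^+$. So this piece contributes $R\Gamma_{\fl \cap \fb'}(E)$ tensored with a vector space in degree zero. Since $\Gamma$ is t-exact and conservative, $\Ind_\xi$ is t-exact. Denote this functor by $\Ind^0_\xi$.

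In general we reduce to this case as in \cite[Prop. 3.3]{Cau}. Filter $\cO_{Y_P}$ by the Koszul complex of the equations in $N'^+$. Then use the Koszul complex of $N^-$ to restrict to $x=0$. This gives $\Phi(\Ind_\xi E)$ a finite filtration with subquotients $\Ind^0_\xi(\Phi E \otimes V)$, where the $\widehat{L}$-modules $V$ add up to
$$\bigoplus_{j,k} \Lambda^j (N^-)^*[j] \otimes \Lambda^k (N'^+)^*[k].$$
These lie in Koszul degree zero, so t-exactness and \eqref{eq:shuffle} follow.

By Proposition \ref{prop:extremal}(1) it suffices to prove \eqref{eq:hbound} for nonzero $E$ in the heart. We have $\deg_\eta \zeta_\xi = \nu_{N^\xi}(\eta) - \nu_N(\eta)$. So Proposition \ref{prop:extremal}(3) gives
\begin{equation}\label{eq:term}
\deg_\eta w([E]\,\zeta_\xi) + \la \eta,\theta \ra + \nu_N(\eta) = h_E(w^{-1}\eta).
\end{equation}
Now apply Proposition \ref{prop:extremal}(3) to $\Ind_\xi E$.
\end{proof}

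\subsection{Adjunctions}

We write $\Delta_\xi = \Ind_\xi$.

\begin{Proposition}\label{prop:adj}
There is a loop shift $\nabla_\xi$ of $\Ind_{-\xi}$ with the following property. For $E \in \sC^\xi(c)$ and $F \in \sC$ with $h_F(\xi) \le c$ there are natural isomorphisms
$$\Hom(\Delta_\xi E, F) \cong \Hom(E, J^c_\xi F), \qquad \Hom(F, \nabla_\xi E) \cong \Hom(J^c_\xi F, E).$$
\end{Proposition}
\begin{proof}
We have $\Hom(\Delta_\xi E,F) = \Hom(E, \pi_*m^!F[-u])$, where $\pi_*$ is the cohomology of the group $U$. We compute the relevant $\xi$-weight space of $\pi_*m^!F[-u]$.

Let $Y'$ be the derived restriction of $Y$ to $\fp \times (N^\xi \oplus N^+)$. The component of $s$ in $N'^-$ vanishes there, so $\widehat{L}$-equivariantly
$$\cO_{Y'} = \cO_{Y_P} \otimes \Sym((N'^-)^*[1]).$$
The map $m$ is the composition of $Y_P \to Y'$, an embedding $Y' \to Y$ with normal bundle $\g^- \oplus N^-$, and a $G/P$-bundle. Therefore
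$$m^!F[-u] = \RHom_{\cO_{Y'}}(\cO_{Y_P}, F'), \qquad F' = F|_{Y'} \otimes \delta_\xi.$$

The complex $F'$ has a finite free resolution over $\C[\fp \times (N^\xi \oplus N^+)]$ with generators $H^*(F_0) \otimes \delta_\xi$. This ring has non-positive $\xi$-weights, and its part of weight zero is $\C[\fl \times N^\xi]$. So the $\xi$-weights of $F'$ are at most $c - \la \xi,\theta \ra$, and the part of this weight is $J^c_\xi F$.

Now consider the natural $\cO_{Y^\xi}$-linear maps
$$\pi_* m^!F[-u] \to m^!F[-u] \to F'.$$
The fiber of the first is filtered by the objects $m^!F[-u] \otimes \Lambda^j(\mathrm{Lie}\,U)^*[-j]$ with $j>0$. The fiber of the second is filtered by the objects $F' \otimes \Sym^j(N'^-)[-2j]$ with $j>0$. All of these have strictly smaller $\xi$-weights. This proves the first isomorphism.

For the second we use the duality $F^\vee = \cH om(F,\cO)$, which is an anti-equivalence because our stacks are quasi-smooth. In this paragraph $\approx$ means isomorphic up to a loop shift depending only on $\xi$. The tangent complex of $\cY$ over $BT$ is $\g\{-2\} \to \g \oplus N \to N'$, and similarly for $\cY_P$. So $m^!\cO \approx \cO$, and therefore
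$$(\Ind_{-\xi}E)^\vee \approx \Ind_{-\xi}(E^\vee)[-2u].$$
The embedding $Y \to Y''$ has normal bundle $N'^+ \oplus N'^-$. Hence
$$\res(F^\vee) \otimes \delta_{-\xi} \approx (\res F \otimes \delta_\xi)^\vee[-2u].$$
In particular $h_{F^\vee}(-\xi) = h_F(\xi) - 2\la \xi,\theta \ra$, while $E^\vee \in \sC^{-\xi}(c-2\la \xi,\theta \ra)$. The first isomorphism for $-\xi$, $E^\vee[-2u]$ and $F^\vee$ now gives the second.
\end{proof}

\subsection{Strata}

Fix a $W$-invariant inner product on the real cocharacters, and a dominant chamber. Define
$$\sS_\xi = \{ E \in \sC^\xi : h_E(\eta) \le (\xi,\eta) \text{ for all } \eta \}.$$
Taking $\eta = \pm\xi$ shows that $\sS_\xi \subset \sC^\xi(\|\xi\|^2)$. By Proposition \ref{prop:extremal}(1) the t-structure restricts to $\sS_\xi$, and its heart $\sS_\xi^\heartsuit$ is a Serre subcategory.

An object $F$ lies in $\sS_0$ if and only if
\begin{equation}\label{eq:window}
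\wt(F) + \theta + \tfrac12 \det N \subset \sum_\beta \big[-\tfrac12\beta, \tfrac12\beta\big].
\end{equation}
This is the weight condition which defines quasi-BPS, or window, categories \cite{PT,BPT}. The category $\sS_\xi$ is the category $\sS_0$ for the data $(L, N^\xi, \theta - (\xi,-))$.

Let $\Xi$ be the set of dominant $\xi$ with $\sS_\xi \ne 0$. The next lemma is a version of Kempf's optimal destabilization \cite{Kem}.

\begin{Lemma}\label{lem:kempf}
Every bounded subset of $\Xi$ is finite. Suppose $F \ne 0$ and $\xi$ is a dominant cocharacter at which $2h_F(\xi) - \|\xi\|^2$ is maximal. Then
$$h_F(\xi) = \|\xi\|^2, \qquad h_F(\eta) \le \|\xi\|\,\|\eta\| \text{ for all } \eta, \qquad 0 \ne J_\xi^{\|\xi\|^2}F \in \sS_\xi.$$
\end{Lemma}
\begin{proof}
For $\xi \in \Xi$ let $\mathfrak{z}$ be the common kernel of the weights of $\fl \oplus N^\xi$. It contains $\xi$ and is one of finitely many rational subspaces. If $\chi$ is a weight of an object of $\sS_\xi$ then $(\xi,\eta) = \la \eta, \chi+\theta \ra$ for all $\eta \in \mathfrak{z}$. So $\xi$ lies in a fixed translate of a lattice in $\mathfrak{z}$, which proves the first claim.

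If $h_F(\eta)>0$, the maximum of $2h_F - \|\cdot\|^2$ on the ray through $\eta$ is $h_F(\eta)^2/\|\eta\|^2$, and it is attained where $h_F = \|\cdot\|^2$. This gives the first two formulas. The last follows from \eqref{eq:derivative} by differentiating at $\xi$.
\end{proof}

Enumerate $\Xi = \{\xi_1,\xi_2,\dots\}$ so that the norms increase weakly. Define
$$\sC_r = \{F \in \sC : h_F(\xi_j) < \|\xi_j\|^2 \text{ for all } j>r\}.$$
Again the t-structure restricts to $\sC_r$, and its heart $\cA_r$ is a Serre subcategory of $\cA$. We write $\sS_r, \Delta_r, \nabla_r$ for $\sS_{\xi_r}, \Delta_{\xi_r}, \nabla_{\xi_r}$, and $J_r$ for $J^c_{\xi_r}$ with $c = \|\xi_r\|^2$.

\begin{Theorem}\label{thm:strat}
We have $\sC_0 = 0$ and $\bigcup_r \sC_r = \sC$, and the objects of each $\sC_r$ have weights in a fixed finite set. The functor $J_r: \sC_r \to \sS_r$ is t-exact with kernel $\sC_{r-1}$. Its left and right adjoints are $\Delta_r$ and $\nabla_r$, and these are t-exact and fully faithful. All three functors preserve nilpotent objects.
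\end{Theorem}
\begin{proof}
Let $F \in \sC_r$ be nonzero. The cocharacter of Lemma \ref{lem:kempf} must be some $\xi_j$ with $j \le r$. So $r>0$ and $h_F(\eta) \le \|\xi_r\|\,\|\eta\|$, which bounds the weights. The lemma also shows that every object lies in some $\sC_r$.

In particular $h_F(\xi_r) \le \|\xi_r\|^2$ on $\sC_r$. The inequality is strict exactly when $F \in \sC_{r-1}$, and exactly when $J_rF=0$. If equality holds then $2h_F - \|\cdot\|^2$ is maximal at $\xi_r$, so $J_rF \in \sS_r$.

Let $E \in \sS_r$ and $j>r$. Then $w\xi_j \ne \xi_r$ for all $w$, so $h_E(w\xi_j) \le (\xi_r,w\xi_j) < \|\xi_j\|^2$. By \eqref{eq:hbound}, $\Delta_rE$ and $\nabla_rE$ lie in $\sC_r$. Exactness and adjunction now follow from Propositions \ref{prop:extremal}, \ref{prop:ind} and \ref{prop:adj}. The statement on nilpotent objects is clear from the definitions.

It remains to show that the unit $E \to J_r\Delta_rE$ is an isomorphism, since full faithfulness of $\nabla_r$ is then formal. We may assume that $E$ is in the heart. By \eqref{eq:term}, the terms of \eqref{eq:shuffle} with $w \notin W_L$ have smaller $\xi_r$-degree than the term with $w=1$. The top term of $\zeta_{\xi_r}$ cancels $\delta_{\xi_r}$, so
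$$[J_r\Delta_rE] = [E].$$
Let $K$ be the kernel of the unit. The map $\Delta_rK \to \Delta_rE$ is injective by exactness and zero by adjunction. So $[K] = [J_r\Delta_rK] = 0$, and $K=0$ by Proposition \ref{prop:extremal}(3). The cokernel of the unit then has class zero, so it vanishes too.
\end{proof}

\begin{Corollary}\label{cor:langlands}
Let $\xi \in \Xi$ and let $E \in \sS_\xi^\heartsuit$ be simple. Then $\Delta_\xi E$ has a simple head, of multiplicity one. This gives a bijection between such pairs $(\xi,E)$ and the simples of $\cA$. The other composition factors of $\Delta_\xi E$ correspond to pairs $(\xi',E')$ with $\|\xi'\| < \|\xi\|$.
\end{Corollary}
\begin{proof}
Write $\xi = \xi_r$. The object $\Delta_rE$ is nilpotent, so it has finite length. Since $J_r\Delta_rE = E$, exactly one composition factor $S$ survives under $J_r$, and $J_rS=E$. By adjunction every simple quotient survives, so the head is $S$.

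Conversely, a simple $S$ lies in $\cA_r$ but not in $\cA_{r-1}$ for a unique $r$. A simple subobject $E \subset J_rS$ gives a surjection $\Delta_rE \to S$. This proves the bijection, which visibly does not depend on the enumeration of $\Xi$. For the last claim, put $\xi$ first among the elements of its norm.
\end{proof}

\subsection{The case $N=0$}\label{sec:N0}

Take $N=0$ and $\theta=0$, and identify weights with cocharacters using the inner product. Then $E \in \sS_\xi$ means that $\wt(E) \subset \{\xi\}$. So $\Xi$ is the set of dominant weights. By minimal resolutions, $\sS_\xi$ is generated by the $T$-twists of $\cO_\fl \otimes \xi$. Since $\RHom_L(\cO_\fl,\cO_\fl) = Z_L$ we get an equivalence
\begin{equation}\label{eq:N0}
\Coh^T(\fl/\!/L) \xrightarrow{\sim} \sS_\xi, \qquad V \mapsto V \otimes_{Z_L} \cO_\fl \otimes \xi\,[\dim (\fn \cap \fl)].
\end{equation}
Its composition with $\Gamma_L$ is $V \otimes_{Z_L} M_L \otimes \xi$, and $M_L$ is flat. So \eqref{eq:N0} is t-exact when the source is graded by Koszul degree. In particular each stratum has one simple up to shifts, and Corollary \ref{cor:langlands} becomes the bijection of \cite{Bez}.

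\section{Derived categories}

\subsection{Deformations}

The following property of $\Delta_r$ is what allows us to remove strata.

\begin{Proposition}\label{prop:deform}
For every $E \in \sS_r^\heartsuit$ there is a surjection $E' \to E$ in $\sS_r^\heartsuit$ such that $\Delta_rE' \to \Delta_rE$ vanishes on every subobject which belongs to $\cA_{r-1}$. If $E$ is nilpotent then $E'$ can be chosen nilpotent.
\end{Proposition}
\begin{proof}
Write $\xi = \xi_r$. We omit loop shifts throughout. As an element of $\fl$, $\xi$ is central and acts by zero on $N^\xi$. Giving $z$ loop weight two, we get an equivariant map
$$Y^\xi \times \bA^1 \to Y^\xi, \qquad (\phi,x,z) \mapsto (\phi - z\xi, x).$$
Let $\widetilde E$ be the pullback of $E$. Let $E_k$ be obtained by restricting $\widetilde E$ to $z^k=0$ and pushing forward along the projection to $Y^\xi$. It is an iterated extension of $k$ copies of $E$. So it lies in $\sS_r^\heartsuit$, it surjects onto $E$, and it is nilpotent if $E$ is. We will take $E' = E_k$ with $k$ large. Consider the function $D \in Z_L$ given by
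$$D(\phi) = \det\big(\phi \,|\, \g/\fl \oplus N/N^\xi\big).$$

We first claim that there is an $\ell$, independent of $k$, such that the endomorphism $\Delta_r(D^\ell)$ of $\Delta_rE_k$ factors through $\nabla_rE_k$. Let $\fl^\circ \subset \fl$ be the locus $D \ne 0$. Conjugation identifies $U \times \fl^\circ$ with $\fl^\circ + \g^+$. Over $\fl^\circ$ the map $s$ preserves the decomposition $N^\xi \oplus N^+$ and is invertible on $N^+$. So $\pi$ is an isomorphism over $D \ne 0$, and its inverse is the natural map $\cY^\xi \to \cY_P$. The same holds for the opposite parabolic.

Now push $\pi^*\widetilde E[u]$ forward along the proper map
$$(m, z, D \circ \pi): \cY_P \times \bA^1 \to \cY \times \bA^1 \times \bA^1.$$
Doing this for both parabolics gives coherent complexes $F^+$ and $F^-$. They are isomorphic where the last coordinate $D$ is nonzero. Clearing denominators we obtain maps $F^+ \to F^- \to F^+$ whose composition is $D^\ell$ for some $\ell$. The claim follows by restricting to $z^k=0$ and pushing forward to $\cY$.

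Next we claim that $\ker(D^\ell|E_k)$ maps to zero in $E$ when $k$ is large. We check this after applying the faithful functor $\Gamma_L^\Sigma$ of Corollary \ref{cor:faithful}. If $V = \Gamma_L^\Sigma(E)$ then $\Gamma_L^\Sigma(E_k) = V[z]/z^k$, and $D$ acts on it by $D(\phi+z\xi)$. The leading coefficient in $z$ of this polynomial is the nonzero constant $D(\xi)$, so $D$ is injective on $V[z]$. By the Artin--Rees lemma, for large $k$ we have
$$D^\ell V[z] \cap z^k V[z] \subset z D^\ell V[z].$$
Thus $D^\ell v \in z^kV[z]$ implies $v \in zV[z]$, which proves the second claim.

Finally let $K \subset \Delta_rE_k$ belong to $\cA_{r-1}$. By adjunction it has no nonzero maps to $\nabla_rE_k$. By the first claim and the exactness of $\Delta_r$ it is contained in $\Delta_r(\ker D^\ell)$. By the second claim it maps to zero in $\Delta_rE$.
\end{proof}

\subsection{Realization}

A \emph{cover} of an object $X$ in degrees $\le 0$ is a map from an object of the heart which is surjective on $H^0$. A category \emph{has covers} if every such $X$ has one. By Lemma \ref{lem:covers} this is equivalent to being the bounded derived category of the heart.

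\begin{Theorem}\label{thm:real}
Each of the categories $\sC$, $\sC_r$ and $\sS_r$ is the bounded derived category of its heart. The same is true for their subcategories of nilpotent objects.
\end{Theorem}
\begin{proof}
Suppose first that $N=0$, and take $\theta=0$. The strata have covers by \eqref{eq:N0}. Lemma \ref{lem:up} and induction show that every $\sC_r$ has covers. Hence $\sC(G,0)$ has covers.

Now let $N$ and $\theta$ be arbitrary and let $X \in \sC^{\le 0}$. Choose a cover $K \to \Phi X$. It factors through the image under $\Phi$ of the adjoint map $\Psi K \to X$. Since $\Phi$ is t-exact and conservative and $\Psi K \in \cA$, this adjoint map is a cover. So $\sC$ has covers.

If $X \in \sC_r^{\le 0}$ then it has a cover in some $\cA_{r'}$. As long as $r'>r$, Proposition \ref{prop:deform} and Lemma \ref{lem:down} let us replace $r'$ by $r'-1$. So $\sC_r$ has covers. Finally, $\sS_r$ is the first term $\sC_1$ of the filtration attached to $(L,N^{\xi_r},\theta-(\xi_r,-))$.

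All these steps preserve nilpotent objects. To start the argument in the nilpotent case, note that a complex of finitely generated graded $Z_L$-modules with finite dimensional cohomology is quasi-isomorphic to its quotient by all sufficiently high degrees.
\end{proof}

\subsection{Projective objects}

\begin{Theorem}\label{thm:proj}
Each of $\cA_r$ and $\sS_r^\heartsuit$ is the category of finitely generated $\Z^2$-graded modules over a finite $Z$-algebra. Every projective $\cP \in \cA_r$ has a filtration with subquotients $\Delta_j(\cP_j)$, where $j \le r$ and $\cP_j \in \sS_j^\heartsuit$ is projective.
\end{Theorem}
\begin{proof}
Suppose that $\cP \in \sC_r$ and that $\RHom_G(\cP,-)$ is t-exact on $\sC_r$. Then $\cP$ has no maps to $\sC_r^{\ge 1}$, so $\cP \in \sC_r^{\le 0}$. It has no maps to $\sC_r^{\le -1}$ either, so any cover of $\cP$ splits. By Theorem \ref{thm:real} it follows that $\cP$ is a projective object of $\cA_r$. The same theorem shows that all projectives have this exactness property.

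We now show that each $\Gamma_\chi$ is representable on $\sC_r$. Let $I_\fb$ be the ideal of $\fb$ and let $\eta$ be a cocharacter which is positive on $\fn$. Let $V_k \subset \C[B/H]$ be the finite dimensional $B$-submodule on which $\eta \ge -k$. There is a natural map
\begin{align*}
\RHom_B(\chi \otimes V_k^* \otimes \cO/I_\fb^k, \Phi F) &\to R\Gamma\big(B, \chi^{-1} \otimes \C[B/H] \otimes \Gamma(F)\big) \\
&= \Gamma_\chi(F).
\end{align*}
Its cone is the $B$-cohomology of a complex built from $\chi^{-1} \otimes H^*(F_0)$ tensored with
$$\big(\C[B/H] \otimes M\big)\big/\big(V_k \otimes M_k\big),$$
where $M_k \subset M$ is the submodule killed by $I_\fb^k$. The $\eta$-weights of this quotient tend to $-\infty$ with $k$, and $\wt(F)$ is bounded on $\sC_r$. A $B$-module with negative $\eta$-weights has no cohomology. So for large $k$ the map is an isomorphism for all $F \in \sC_r$.

Restriction from $G$ to $B$ has a left adjoint, because $G/B$ is smooth and projective. So do $\Phi$ and, by Theorem \ref{thm:strat}, the inclusion $\sC_r \subset \sC$. Applying these adjoints gives an object which represents $\Gamma_\chi$.

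Choose $\Sigma$ containing all weights of objects of $\sC_r$. We obtain $\cP \in \sC_r$ with $\RHom_G(\cP,-) = \Gamma^\Sigma$. It is projective by the first paragraph. By Corollary \ref{cor:faithful} every object of $\cA_r$ is a quotient of a finite sum of shifts of $\cP$, and the algebra $\Gamma^\Sigma(\cP)$ of maps from $\cP$ to its shifts is finite over $Z$. This proves the first claim for $\cA_r$. It follows for $\sS_r^\heartsuit$ as in Theorem \ref{thm:real}, since $Z_L$ is finite over $Z$.

Finally let $\cP \in \cA_r$ be any projective and let $\cP^\flat$ be the cone of $\Delta_rJ_r\cP \to \cP$. The object $J_r\cP$ is projective because $\nabla_r$ is exact. On $\sC_{r-1}$ we have $\RHom_G(\cP^\flat,-) = \RHom_G(\cP,-)$, so $\cP^\flat$ is a projective object of $\cA_{r-1}$. We get a short exact sequence
$$0 \to \Delta_rJ_r\cP \to \cP \to \cP^\flat \to 0$$
and conclude by induction on $r$.
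\end{proof}

\section{Quivers}

\subsection{Slopes}\label{sec:slopes}

We return to $\cY_a$. We use the standard inner product and regard $\theta \in \R^I$ as the weight $\sum_i \theta_i \det V_i$. An object $F$ is \emph{semistable of slope $\mu$} if
$$h_F(\eta) \le \mu \tr(\eta) \quad \text{for all } \eta.$$
These objects form the quasi-BPS category of slope $\mu$, which is $\sS_\xi$ for the scalar $\xi = \mu$. Since $h_{F \boxtimes F'}(\eta,\eta') = h_F(\eta) + h_{F'}(\eta')$, inequality \eqref{eq:hbound} shows that the semistable objects of a given slope are closed under the Hall product.

A dominant $\xi$ is determined by its eigenvalues $\mu_1 > \dots > \mu_k$ and the dimension vectors $a_1,\dots,a_k$ of its eigenspaces. We have $\|\xi\|^2 = \sum_j |a_j|\mu_j^2$. A nonzero product $F_1 \boxtimes \dots \boxtimes F_k$ lies in $\sS_\xi$ exactly when each $F_j$ is semistable of slope $\mu_j$. Up to loop shifts, $\Delta_\xi$ sends it to $F_1 * \dots * F_k$ and $\nabla_\xi$ sends it to $F_k * \dots * F_1$. The functor $\boxtimes$ is t-exact because $\Gamma(F \boxtimes F') = \Gamma(F) \otimes \Gamma(F')$.

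Theorem \ref{thm:main1} now follows from Corollary \ref{cor:faithful}, Proposition \ref{prop:ind} and Theorems \ref{thm:strat}, \ref{thm:real} and \ref{thm:proj}. Theorem \ref{thm:main2} follows from Corollary \ref{cor:langlands} and the next lemma. It implies Corollary \ref{cor:main}, because bounded subsets of $\Xi$ are finite.

\begin{Lemma}
The simples of $\cA(G_1 \times G_2, N_1 \oplus N_2)$ are the products $S_1 \boxtimes S_2$ of simples. The two factors are determined up to shifts.
\end{Lemma}
\begin{proof}
A simple $S$ is a quotient of $\Psi K$ for any simple $K \subset \Phi S$. By Section \ref{sec:N0}, $K$ is a quotient of an external product of two objects of finite length. As $\Psi$ commutes with $\boxtimes$, the simple $S$ is also a quotient of such a product $X_1 \boxtimes X_2$.

By the K\"unneth formula, a nonzero map $X_1 \boxtimes X_2 \to S_1 \boxtimes S_2$ has the form $\sum_{k=1}^n f_k \boxtimes g_k$, where the $f_k$ and the $g_k$ are linearly independent maps to shifts of $S_1$ and $S_2$. Omitting shifts, it is the composition of the surjections
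$$X_1 \boxtimes X_2 \to S_1^{\oplus n} \boxtimes S_2^{\oplus n} \to S_1 \boxtimes S_2.$$
So every simple subobject of $S_1 \boxtimes S_2$ is the whole object. Composition series of $X_1$ and $X_2$ then show that there are no other simples. Uniqueness also follows from the K\"unneth formula.
\end{proof}

\subsection{Slope zero}

Suppose that $Q$ has no loops and $\theta=0$. Let $b_{ij}$ be the number of edges from $i$ to $j$ and put $n = |a|$. Consider $\bigoplus_\bi \C[z_1,\dots,z_n]$, where $\bi = (i_1,\dots,i_n)$ runs over the words of content $a$. The quiver Hecke algebra $R_a$ \cite{KL,Rou} is the algebra of operators on this space generated by the projections, the $z_k$, and operators $\tau_k$ from the summand $\bi$ to the summand $s_k\bi$ \cite[Prop. 3.12]{Rou}. These are
$$\tau_k f = \frac{s_kf - f}{z_k - z_{k+1}} \ \text{ if } i_k = i_{k+1}, \qquad \tau_k f = s_k\big((z_k-z_{k+1})^{b_{i_ki_{k+1}}} f\big) \ \text{ otherwise.}$$
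By \cite[Thm. 3.7]{Rou} the operators from $\bi$ to $\bj$ form a free $\C[z_1,\dots,z_n]$-module with one generator for each permutation $w$ taking $\bi$ to $\bj$. If $\deg z_k=1$, this generator has degree
\begin{equation}\label{eq:degree}
\sum_{k<l,\ w(k)>w(l)} (b_{i_ki_l} - \delta_{i_ki_l}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Choose $\xi$ with $n$ distinct eigenvalues, so that listing them in decreasing order spells the word $\bi$. Then $L=H$ and $N^\xi=0$. Put $\cP_\bi = \Ind_\xi \cO_\fh$. By Proposition \ref{prop:ind} it lies in $\sS_0^\heartsuit$. By Proposition \ref{prop:adj} we have $\RHom_G(\cP_\bi,F) = (J^0_\xi F)^H$ for $F \in \sS_0$. This is t-exact, so $\cP_\bi$ is projective. Let $A$ be the algebra of maps from $\bigoplus_\bi \cP_\bi$ to its shifts.

By exactness of $\Ind_\xi$, nonzero homogeneous elements of $Z$ act injectively on each $\cP_\bj$, hence on $A$. So $A$ embeds in the corresponding algebra over the locus where $\phi$ has $n$ distinct eigenvalues. There $\cY_a$ is the quotient of an open set $\fh^\circ \subset \fh$ by $N_G(H) \times T$. As in the proof of Proposition \ref{prop:deform}, induction becomes pushforward along a finite \'etale map, up to the shift $[u]$. In particular $\cP_\bi$ comes from the structure sheaf of the $W$-cover $[\fh^\circ/\widehat{H}]$. Taking invariant sections embeds $A$ in the algebra of operators on $\bigoplus_\bi \C(z_1,\dots,z_n)$.

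We claim that the image contains $R_a$. It contains the projections and the $z_k$. By associativity of the Hall product it suffices to construct $\tau_1$ when $n=2$.

If $\bi = (i,i)$ then $\cP_\bi[-1]$ is the pushforward of the structure sheaf of the Grothendieck resolution of $\mathfrak{gl}_2$. This equals $\cO_\g \otimes_Z \C[z_1,z_2]$, and $\tau_1$ acts on the second factor.

If $\bi = (i,j)$ with $i \ne j$ then $\cO_Y$ is the derived tensor product over $\C[z_1,z_2]$ of the rings
$$O_e = \C[z_1,z_2,x_e]/((z_1-z_2)x_e),$$
one for each edge joining $i$ and $j$. The object $\cP_{(i,j)}$ is the product of $O_e/x_e$ for the edges $i \to j$ and of $O_e$ for the edges $j \to i$. For $\cP_{(j,i)}$ the roles are reversed. The maps $z_1-z_2: O_e/x_e \to O_e$ and the projections $O_e \to O_e/x_e$ together give $\tau_1$. This proves the claim.

It remains to compare graded dimensions. Let $\xi'$ correspond to $\bj$. By \eqref{eq:shuffle} the class $[J^0_\xi \cP_\bj]$ is the sum over $w \in W$ of the terms of top $\xi$-degree in $\zeta_{w\xi'}/\zeta_\xi$. This ratio is a product over pairs of basis vectors. Consider a pair with colors $i$ and $j$, in this order for $\xi$. Its factor is $1$ if $w\xi'$ orders it in the same way. Otherwise the top term of its factor is $q^{2\delta_{ij} - 2b_{ij}}$. Since $z_k$ has character $q^{-2}$, this agrees with \eqref{eq:degree}. Hence $A = R_a$.

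By Theorem \ref{thm:proj} we can add a projective generator to $\bigoplus_\bi \cP_\bi$. This presents $R_a$ as a corner of an algebra whose modules form $\sS_0^\heartsuit$, and gives the Serre quotient. The simple graded $R_a$-modules correspond to the dual canonical basis by \cite{VV}.
\end{proof}

\subsection{An example in type $A_2$}\label{sec:A2}

We explain why Theorem \ref{thm:main1}(4) fails for $\rH_Q$. Let $Q$ have a single edge $1 \to 2$ and take $a = (1,1)$, so that $N$ has one weight $\beta$. The category $\rH_Q$ is defined using the derived fiber of $Y$ over $\phi=0$.

By \cite[Sect. 5.2]{Cau} its simples, up to shifts, are the sheaves $S_\chi = \cO_N \otimes \chi$. A Hall product of simples at the two vertices has length two, and its factors have weights differing by $\beta$. We have $\wt(S_\chi) = \{\chi\}$. So by \eqref{eq:window}, if $\theta$ is generic then each coset of $\Z\beta$ contains exactly one $\chi$ with $S_\chi$ semistable. The standard objects with heads $S_{\chi \pm \beta}$ both have socle $S_\chi$.

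In $\rH_Q$ the functor $\Phi$ takes values in $\hG$-modules, so the projective cover of $S_\chi$ is $\Psi(\chi)$. By \eqref{eq:PhiPsi} it has the four factors $S_\chi, S_{\chi+\beta}, S_{\chi-\beta}, S_\chi$. A standard filtration would contain both standard objects above and would end with a nonzero semistable quotient. This requires at least five factors.

\appendix

\section{Covers}

This appendix contains the formal arguments used in Theorem \ref{thm:real}. All categories are stable and carry bounded t-structures. Note that a map from the heart to an object in degrees $\le 0$ is a cover exactly when its cone lies in degrees $\le -1$.

\begin{Lemma}\label{lem:covers}
The realization functor $D^b(\sD^\heartsuit) \to \sD$ is an equivalence if and only if $\sD$ has covers.
\end{Lemma}
\begin{proof}
In $D^b(\sD^\heartsuit)$ a complex with terms in degrees $\le 0$ is covered by its term in degree zero. Conversely, let $\alpha: X \to F[n]$ with $X,F \in \sD^\heartsuit$ and $n>0$. A cover of the fiber of $\alpha$ gives a surjection $X' \to X$ which kills $\alpha$. This is the criterion of \cite[Prop. 3.1.16]{BBD} for realization to be an equivalence.
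\end{proof}

Now let $J: \sD \to \sS$ be a t-exact functor with kernel $\sD'$. Suppose that it has a left adjoint $\Delta$ and a right adjoint $\nabla$, both t-exact and fully faithful. Write $X^\flat$ for the cone of $\Delta JX \to X$. The functor $X \mapsto X^\flat$ is left adjoint to the inclusion of $\sD'$.

Suppose that $X \in \sD^{\le 0}$ and that $E \to JX$ is a cover. Put
\begin{equation}\label{eq:XE}
X_E = X \times_{\nabla JX} \nabla E.
\end{equation}
Then $JX_E = E$. Since $\nabla$ is t-exact, the cone of $X_E \to X$ lies in $\sD^{\le -1}$. So $X_E \in \sD^{\le 0}$ and $X_E \to X$ is surjective on $H^0$. If $X$ is in the heart then so is $X_E$.

\begin{Lemma}\label{lem:up}
If $\sD'$ and $\sS$ have covers then so does $\sD$.
\end{Lemma}
\begin{proof}
Let $X \in \sD^{\le 0}$. By \eqref{eq:XE} we may assume that $JX$ is in the heart. Since $X^\flat \in \sD'^{\le 0}$ it has a cover $F \to X^\flat$. The fiber product $X \times_{X^\flat} F$ is an extension of $F$ by $\Delta JX$, so it lies in the heart. Its map to $X$ has the same cone as $F \to X^\flat$, so it is a cover.
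\end{proof}

\begin{Lemma}\label{lem:down}
Suppose that every $E \in \sS^\heartsuit$ admits a surjection $E' \to E$ such that $\Delta E' \to \Delta E$ vanishes on all subobjects lying in $\sD'$. If $F \in \sD'^{\le 0}$ has a cover in $\sD$ then it has a cover in $\sD'$.
\end{Lemma}
\begin{proof}
A cover $X \to F$ factors through $X^\flat$. This object lies in degrees $-1$ and $0$, and $H^{-1}(X^\flat)$ is a subobject of $\Delta JX$ which belongs to $\sD'$. Choose $E' \to JX$ as in the hypothesis and put $X' = X_{E'}$. Then $X'^\flat \to X^\flat$ is surjective on $H^0$ and zero on $H^{-1}$. It therefore factors through $H^0(X'^\flat)$, and the resulting map $H^0(X'^\flat) \to F$ is a cover.
\end{proof}

\begin{thebibliography}{BKM}

\bibitem[Ach]{Ach} P. Achar, \emph{Perverse coherent sheaves on the nilpotent cone in good characteristic}, Proc. Sympos. Pure Math. 86 (2012).

\bibitem[AB]{AB} D. Arinkin and R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. 10 (2010).

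\bibitem[Bei]{Bei} A. Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math. 1289 (1987).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bez]{Bez} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003).

\bibitem[BKM]{BKM} J. Brundan, A. Kleshchev and P. McNamara, \emph{Homological properties of finite-type Khovanov--Lauda--Rouquier algebras}, Duke Math. J. 163 (2014).

\bibitem[BS]{BS} J. Brundan and C. Stroppel, \emph{Semi-infinite highest weight categories}, Mem. Amer. Math. Soc. 293 (2024).

\bibitem[BPT]{BPT} C. Bu, T. P\u{a}durariu and Y. Toda, \emph{Semiorthogonal decompositions for stacks}, arXiv:2605.25976.

\bibitem[Cau]{Cau} S. Cautis, \emph{Abelian Hall categories}, arXiv:2508.04631.

\bibitem[CV]{CV} S. Cautis and E. Vasserot, \emph{Duality functors for Coulomb branches I}, arXiv:2609.39122.

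\bibitem[CW]{CW} S. Cautis and H. Williams, \emph{Canonical bases for Coulomb branches of 4d $\mathcal{N}=2$ gauge theories}, arXiv:2306.03023.

\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[KKK]{KKK} S.-J. Kang, M. Kashiwara and M. Kim, \emph{Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras}, Invent. Math. 211 (2018).

\bibitem[Kem]{Kem} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[KL]{KL} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory 13 (2009).

\bibitem[Kop]{Kop} C. Koppensteiner, \emph{Exact functors on perverse coherent sheaves}, arXiv:1305.1355.

\bibitem[Kun]{Kun} \emph{The K\"unneth formula for preprojective stacks and integral slope factorization for the twisted Hall product}, arXiv:2612.13185.

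\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[Neg]{Neg} A. Negu\c{t}, \emph{Shuffle algebras for quivers and R-matrices}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[Pad]{Pad} T. P\u{a}durariu, \emph{Generators for K-theoretic Hall algebras of quivers with potential}, Selecta Math. 30 (2024).

\bibitem[PT]{PT} T. P\u{a}durariu and Y. Toda, \emph{Quasi-BPS categories for symmetric quivers with potential}, arXiv:2309.08425.

\bibitem[Rou]{Rou} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem[SVV]{SVV} P. Shan, M. Varagnolo and E. Vasserot, \emph{Coherent categorification of quantum loop algebras: the $SL(2)$ case}, arXiv:1912.03325.

\bibitem[SvdB]{SvdB} \v{S}. \v{S}penko and M. Van den Bergh, \emph{Semi-orthogonal decompositions of GIT quotient stacks}, Selecta Math. 27 (2021).

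\bibitem[TW]{TW} P. Tingley and B. Webster, \emph{Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras}, Compos. Math. 152 (2016).

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. 659 (2011).

\end{thebibliography}

\end{document}
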